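\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem*{Prop}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title{The equation $\omega(n)=\omega(n+h)=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Every non-zero integer is infinitely often the difference, and every
large integer is the sum, of two products of exactly four distinct
primes. For all fixed $k\geq 4$ and $h\neq 0$ we find the order of
magnitude of the number of $n\leq x$ with $\omega(n)=\omega(n+h)=k$.
\end{abstract}
\maketitle

Our aim is an analogue of the conjectures of de Polignac and Goldbach.

\begin{Theo}
Every integer $h\neq 0$ is in infinitely many ways the difference of
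two products of exactly four distinct primes. Every sufficiently large
integer is the sum of two such products.
\end{Theo}

This is the case $k_1=k_2=4$ of a counting result.

\begin{Theo}
Fix $\varepsilon\in\{0,1\}$ and integers $k_1\geq 2+\varepsilon$,
$k_2\geq 4$ with $k_1+k_2\geq 7+\varepsilon$. Put
$\kappa=k_1+k_2-2-\varepsilon$.

{\rm (i)} For every fixed $h\neq 0$ with $h\equiv\varepsilon\pmod 2$
and all large $x$,
\[
\#\{n\leq x:\ \omega(n)=k_1,\ \omega(n+h)=k_2\}\asymp
\frac{x(\log\log x)^{\kappa}}{(\log x)^2}.
\]
The lower bound remains true if $n(n+h)$ is required to be squarefree.

{\rm (ii)} For every large $N\equiv\varepsilon\pmod 2$ there are
$\gg N(\log\log N)^{\kappa}/(\log N)^2$ positive integers $n<N$ such
that $n$ and $N-n$ are squarefree, $\omega(n)=k_1$ and
$\omega(N-n)=k_2$.
\end{Theo}

For example, $d(n)=d(n+1)=16$ infinitely often, and there are
infinitely many products $n$ of two odd primes for which $n+2$ is a
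product of five primes.

Heath-Brown \cite{HB} showed that $d(n)=d(n+1)$ has infinitely many
solutions, and Schlage-Puchta \cite{SP} did the same for $\omega$.
Neither proof identifies the common value. Goldston, Graham, Pintz and
Y{\i}ld{\i}r{\i}m \cite{GGPY} could prescribe it: any $k\geq 3$ for
$\omega$, any $k\geq 4$ for $\Omega$, and any multiple of $24$ for
$d$. To cover all shifts $h$ they need $k\geq 6$, $k\geq 5$ and
multiples of $288$, respectively. These arguments sieve a fixed system
of linear forms. They do not give the order of magnitude, nor
squarefree solutions, nor anything like (ii). Tao and Ter\"av\"ainen
\cite{TT} counted all solutions of $\omega(n)=\omega(n+1)$ up to $x$
for most $x$, but almost all of these have about $\log\log x$ prime
factors.

We use the divisibility graphs which go back to Tao \cite{Tao},
Helfgott and Radziwi{\l}{\l} \cite{HR} and Pilatte \cite{Pil}. From
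the dilation graphs of OpenAI \cite{O1,O2} we take the idea of
multiplying the equation by a long list of auxiliary primes, a few of
which are exchanged at each step. The exclusion of badly distributed
lists, the passage to independent residues by a high moment, and the
distinction between primes which are forgotten and primes which are
remembered also come from this line of work. It has been developed in
\cite{LWW,Lich,Wal}, where the number of exchanged primes may be taken
as large as is convenient. We may have only five. The new ingredients
are an estimate for a single step, acting on functions of low degree,
which saves almost the square root of the number of possible
exchanges, and a polynomial filter which removes the major arcs. No
result of the papers just named is assumed. Part (i) needs only
classical tools, for which see \cite{IK}. Part (ii), and hence the
second half of Theorem 1, also uses the theorem of \cite{O3} that no
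Dirichlet $L$-function vanishes in $\Re s>7/8$.

Theorem 2 will follow from a mean square estimate. Put
$K=k_1-1-\varepsilon$ and $K'=k_2-1$, so that
\[
K\geq 1,\qquad K'\geq 3,\qquad \kappa=K+K'\geq 5 .
\]
Let $x$ be large, $0<|h|\leq x$ and $L=\log x$. Let $0<c\leq 10^{-3}$
be small in terms of $\kappa$, and put $Q=\exp(L^c)$,
$Q_0=\exp(L^{c/2})$. Choose powers of two
$Q_0\leq P_1<\dots<P_\kappa\leq Q/2$. The $\nu$-th \emph{bank} is the
set of primes in $(P_\nu,2P_\nu]$ not dividing $h$. Its reciprocal sum
is $\cL_\nu\asymp 1/\log P_\nu$, and we give a prime $p$ in it the
probability $1/(p\cL_\nu)$. The first $K$ banks are the $a$-banks and
consist of $a$-primes; the others are the $b$-banks and consist of
$b$-primes. The letters $a,a'$ denote products of one random prime from
each $a$-bank, and $b$ is formed likewise. Write $P_a=P_1\cdots P_K$,
$P_b=P_{K+1}\cdots P_\kappa$ and $X=x/P_b$. Call an integer rough if
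it has no prime factor $\leq Q$, and let
$\Theta=\prod_{p\leq Q}(1-1/p)$. Fix a sign $\sigma$, put
\[
g(m)=1_{|m|\text{ prime}}\log|m|-\Theta^{-1}1_{m\text{ rough}}
\qquad(2^{-\kappa-4}X<\sigma m\leq X)
\]
and $g(m)=0$ otherwise, and define
\[
G(n)=\E_b\,(bP_b)^{1/2}1_{b\mid n}\,g(n/b).
\]

\begin{Theo}
With $m$ running over the integers divisible by no $a$-prime,
\[
\sum_m\Big|\E_a\,(a/P_a)^{1/2}G(am+h)\Big|^2\ll\frac{x}{P_a}L^{-1.01},
\]
uniformly in $h$ and the $P_\nu$. If the constant may depend on $h$,
the proof does not use {\rm\cite{O3}}.
\end{Theo}

We first deduce Theorem 2. For (i) take $\sigma=1$. For (ii) take
$x=N$, $h=-N$ and $\sigma=-1$. Put $X_1=x/(2^{K+3}P_a)$. Theorem 3,
restricted to $m=2^\varepsilon p$, and Cauchy's inequality give
\begin{equation}\label{bil}
\sum_{X_1<p\leq 2X_1}\E_a\,(a/P_a)^{1/2}G(2^\varepsilon ap+h)
\ll X_1L^{-1.005}.
\end{equation}
Every quotient $(2^\varepsilon ap+h)/b$ lies in the range used to
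define $g$. We count those which are rough integers. They are never
divisible by a prime $\ell\leq Q$ dividing the even number
$2^\varepsilon ah$, and any other prime $\ell$ divides them with
density at most $1/(\ell-1)$. By the fundamental lemma of the sieve,
with level $x^{1/4}$, their number for given $a,b$ is
$\gg\Theta X_1/(bL)$ apart from remainder terms. These are negligible
after summation over $b$ by the Bombieri--Vinogradov theorem, since a
modulus is divisible by at most $L^{K'}$ numbers $b$. So the rough part
of $g$ contributes $\gg X_1/L$ in absolute value to \eqref{bil}, and
therefore so does the prime part. A solution of
$2^\varepsilon ap+h=\sigma bp'$ has weight
$\ll L/(P_a\prod\cL_\nu)$. Hence there are $\gg xL^{-2}\prod\cL_\nu$
solutions. Different choices of $P_1<\dots<P_\kappa$ give different
$n=2^\varepsilon ap$, and the sum of $\prod\cL_\nu$ over all choices
is $\gg(\log L)^\kappa$. This proves both lower bounds.

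The upper bound in (i) is standard. Put $z=x^{1/(10k_1+10k_2)}$.
Discard $n\leq\sqrt x$, and those $n$ for which $n$ or $n+h$ is
divisible by some $p^e>z$ with $e\geq 2$. For the other $n$, the
$z$-smooth parts $u,u'$ of $n,n+h$ satisfy $uu'\leq x^{1/10}$,
$\omega(u)<k_1$ and $\omega(u')<k_2$. For given $u,u'$ the sieve
allows $\ll x/(uu'L^2)$ values of $n$. The sum of $1/(uu')$ is
$\ll(\log L)^\kappa$, because $uu'$ is even when $h$ is odd.

\medskip

What is left is Theorem 3. Since $g$ has mean square of order $L$, we
must save more than $L^2$ in an operator norm. With $t$ auxiliary
primes from each bank we can hope to save $t^{\kappa/2}$. The graph
also has large eigenvalues coming from the major arcs, and we suppress
these by a polynomial of degree about $r$. The moment argument then
involves about $tr$ congruences, whereas an integer of size $x$ is
equidistributed with respect to fewer than $L$. There is just room for
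\[
t=\lfloor L^{0.84}\rfloor,\qquad r=\lfloor L^{0.155}\rfloor,\qquad
s=\lceil t\log Q\rceil .
\]
Let $A$ be a large constant depending on $\kappa$, and put $R=L^{4A}$.
Divide each $(P_\nu,2P_\nu]$ into $\lceil L^A\rceil$ equal intervals,
which cut the bank into \emph{cells}. By the prime number theorem, a
prime has probability at most $L^{A+1}/P_\nu$ conditionally on its
cell.

Let $\Lambda$ be a list of $t$ independent random primes from each
bank. We use the same letter for a list and for its product. Deleting
the last entry of each $b$-bank leaves a list $E$. Deleting then the
last entry of each $a$-bank leaves $D$. Thus $\Lambda=Eb=Dab$. We write
$b\subset\Lambda$ for any of the $t^{K'}$ choices of one entry from
each $b$-bank, and $a\subset E$ similarly.

Put $n_0=\lceil L^c\rceil$. Call $\Lambda$ \emph{good} if no residue
class modulo an $a$-prime contains more than $n_0^\kappa$ of the
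$b\subset\Lambda$, and no class modulo a $b$-prime contains more than
$n_0^\kappa$ of the $a\subset E$. If this fails, some $n_0$ choices in
one class use distinct entries of one bank. Given the other banks, each
of these entries must lie in a prescribed class, which has probability
$\ll L/Q_0$. So $\Lambda$ fails to be good with probability
$\ll Q^2(t^\kappa L^2/Q_0)^{n_0}\ll 1/Q$. It fails to be squarefree
with probability $\ll L^3/Q_0$.

We work on two spaces at once. One is $\Z$ with counting measure and
the shift $Uv(y)=v(y+h)$. The other is $\cX=\prod_p\Z/p\Z$, the product
being over all primes in the banks, with its probability measure and
the shift $Uv(y)=e(\theta)v(y+h)$. Here $e(\theta)=e^{2\pi i\theta}$
and $\theta$ is a real parameter. On either space we consider functions
$f(\Lambda,y)$, defined for $\Lambda\mid y$ and vanishing unless
$\Lambda$ is squarefree, with the norm
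\[
\|f\|^2=\E_\Lambda\,\Lambda\int_{\Lambda\mid y}|f(\Lambda,y)|^2\,dy .
\]
All lists have the same weight in this norm. Functions $u(E,y)$ are
treated in the same way. Let $V$ be the orthogonal projection onto
those $f$ which are symmetric in the entries of each bank, and which
vanish unless $\Lambda$ is good and every $b$-prime dividing $y$
divides $\Lambda$. Define
\begin{gather*}
\partial f(E,y)=\E_b\,b1_{b\mid y}f(Eb,y),\qquad
Su(E,\cdot)=U^Eu(E,\cdot),\\
\langle Zu,u'\rangle=\E_{D,a,a'}\,Daa'\int^*u(Da,y)\overline{u'(Da',y)}\,dy .
\end{gather*}
The star means that $Daa'$ is squarefree and divides $y$, and that no
other $a$-prime divides $y$. Given $(E,y)$, at most one $b$ contributes
to $\partial Vf$, and at most one $a'$ to the last integral. Hence
$\partial V$ and $Z$ have norm $\ll L^{O(c)}$.

Next we define the filter. Fix a smooth even $w_0$ with
$1_{[-2,2]}\leq w_0\leq 1_{[-3,3]}$, and let
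\[
\rho_P(\alpha)=\sum_{l/q}w_0\big(P(\alpha-l/q)/R\big),
\]
summed over all reduced fractions with $q\leq R$. This function has
period $1$ and values in $[0,1]$. Its Fourier coefficients $w_P(j)$ are
real and even, and those with $|j|>P^3$ have total size $O(1/P)$. Let
$i$ be a position in $E$, in a bank $(P,2P]$. If its entry is $p$, in
the cell $I$, and $E=E'p$, put
\[
M_iu(E,\cdot)=\sum_{|j|\leq P^3}w_P(j)\,U^{jE'}
\Big(\E_{p'\in I}\,p'1_{p'\mid\,\cdot}\,u(E'p',\cdot)\Big).
\]
This operator is self-adjoint. Let $M_a$ and $M_b$ be the means of the
$M_i$ over the positions of $E$ in the $a$-banks and in the $b$-banks.
Define polynomials of degree $O(r)$ by
\[
\Phi(\sin^2\phi)=\Big(\frac{\sin r\phi}{r\sin\phi}\Big)^{2\kappa},
\qquad \Phi(z)=1-z\Psi(z).
\]
On $[0,1]$ we have $0\leq\Phi(z)\leq\min(1,(r^2z)^{-\kappa})$. By
Bernstein's inequality, $\Phi\ll 1$ and $\Psi\ll r^2$ within distance
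$r^{-2}$ of $[0,1]$, and the coefficients are $e^{O(r)}$. With $i_0$
the last position in the first bank, set
\[
T=\Phi(M_a)\,S\,\Phi(M_b)\,\partial V,\qquad B=T^*Z(1-M_{i_0})T .
\]

A function $v$ on $\cX$ is an orthogonal sum $\sum_\cS v_\cS$, where
$v_\cS$ depends only on the coordinates $y_p$ with $p\in\cS$ and has
mean zero in each of them. Its \emph{degree} is the largest $|\cS|$
with $v_\cS\neq 0$. The degree of $f$ is the largest degree of the
$f(\Lambda,\cdot)$, viewed as functions of the $y_p$ with
$p\nmid\Lambda$. We also write
$\|v\|_*^2=\sum 4^{|\cS|}\|v_\cS\|^2$.

\begin{Prop}
On $\cX$, for every $\theta$ and all $f,f'$ of degree at most $L$, we
have $|\langle Yf,f'\rangle|\leq\eta\|f\|\,\|f'\|$ in the following
cases: $Y=B$ and $\eta=L^{-2.01}$; or $Y$ is one of $M_i$,
$\Phi(M_a)$, $\Psi(M_a)$, $\Psi(M_b)$ and $\eta=L$.
\end{Prop}

Assume this for the moment. Call a function on $\Z$ \emph{tame} if it
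is supported on $|y|\leq xe^{O(s)}$ and bounded by $x^{-1/2}e^{O(s)}$.
All our operators preserve tameness.

\begin{Lem}
For $Y,\eta$ as in the Proposition and every tame $F$ on $\Z$, we have
$\|YF\|\ll\eta\|F\|^{1-1/s}$.
\end{Lem}

\begin{proof}
A product of at most $2s$ factors $Y,Y^*$ sends $f$ to
\[
\sum_{\Lambda'}\sum_{|j|\leq e^{O(s)}}k(\Lambda,\Lambda',j;y)\,
U^jf(\Lambda',y).
\]
Here $k$ is a linear combination, with coefficients of total size
$Q^{O(rs)}$, of indicators of sets of the following kind: the residue
of $y$ is prescribed modulo $O(rs)$ primes, and $O(rs)$ residues are
forbidden modulo each other prime in the banks. The expression is the
same on $\Z$ and on $\cX$. Let $k_\Lambda(y)=k(\Lambda,\Lambda,0;y)$ be
the diagonal coefficient of $(Y^*Y)^s$.

On $\cX$, let $v_0$ be the unit vector which is constant in $y$ and
supported on one list $\Lambda$. The mean of $k_\Lambda$ over
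$\Lambda\mid y$ is $\int_0^1\langle(Y^*Y)^sv_0,v_0\rangle\,d\theta$.
Let $v_1,\dots,v_{2s}$ arise from $v_0$ by applying $Y$ and $Y^*$
alternately. Each of the above indicators is a product of functions of
one coordinate, so its $*$-norm is at most
$2^{O(rs)}\prod_p(1+O(rs/p))=e^{O(rs)}$. Hence the part of $v_l$ of
degree $>L$ has norm at most $2^{-L}Q^{O(rs)}$. Since
$\|Y\|\leq Q^{O(r)}$, the Proposition gives
\[
\|v_l\|\leq\eta\|v_{l-1}\|+2^{-L}Q^{O(rs)}.
\]
As $rs(\log Q)^3\ll L^{0.999}$, the mean of $k_\Lambda$ on $\cX$ is at
most $2\eta^{2s}$.

Now let $y=\Lambda n$, where $n$ runs over an interval of at least $x$
integers. Apply the Bonferroni inequalities with
$u=\lceil rs(\log Q)^2\rceil$ terms. The density of each of our sets
differs from its density on $\cX$ by at most
\[
O(rs)^u/u!+Q^{O(u)}/x\leq e^{-u}.
\]
Thus $k_\Lambda$ has mean at most $3\eta^{2s}$ over such $y$.

On $\Z$ the matrix $(Y^*Y)^s$ is positive semidefinite and has
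$e^{O(s)}$ non-zero entries in each row. Each entry is at most the
geometric mean of the two corresponding diagonal entries. Therefore
\[
\langle(Y^*Y)^sF,F\rangle\leq e^{O(s)}\E_\Lambda\,\Lambda
\sum_y|F(\Lambda,y)|^2k_\Lambda(y)\leq e^{O(s)}\eta^{2s}.
\]
Finally, $\|YF\|^{2s}\leq\|F\|^{2s-2}\langle(Y^*Y)^sF,F\rangle$ by
H\"older's inequality.
\end{proof}

Call a tame function \emph{small} if its norm is $\ll L^{-C}$ for every
$C$. For $h'\in\{0,h\}$ and squarefree $E$ let
$G_{h'}(E,y)=(Ex)^{-1/2}G(y/E+h')$, so that $SG_0=G_h$. The next lemma
is the only place where cancellation in $g$ is used. Its proof follows
the pattern of Matom\"aki and Radziwi{\l}{\l} \cite{MR}.

\begin{Lem}
The functions $M_iG_0$ and $M_iG_h$ are small for every $i$.
\end{Lem}

\begin{proof}
Note that $G\ll L^{O(1)}$. At $y=E'n$, the value of $M_iG_{h'}$ is
$(E'Px)^{-1/2}\sum_jw_P(j)f(n+jh)$ times a factor $\ll L^{A+1}$, where
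\[
f(n)=\sum_{pn'=n}\gamma(p)G(n'+h')
\]
and $|\gamma|\leq 1$ is supported on a cell. In $\|M_iG_{h'}\|^2$ each
$n\neq 0$ is counted for $O(L)$ primes $p\mid n$, and $n=0$ contributes
$Q^{O(1)}/x$. By Parseval's identity it suffices to show, for
$q\leq R$ and every $C$, that
\begin{equation}\label{maj}
\int_{\|h\alpha-l/q\|\leq 3R/P}\Big|\sum_nf(n)e(n\alpha)\Big|^2d\alpha
\ll PxL^{-C}.
\end{equation}
If $h\alpha\equiv l/q+\beta$, the shift $h'=h$ merely multiplies
$\gamma(p)$ by $e(-pl/q-p\beta)$. Taking the supremum over $\beta$ in
this factor costs $O(R)$ by Sobolev's inequality. So we may assume
$h'=0$.

We have $\sum|f|^2\ll L^{O(1)}PP_b\sum|g|^2$ for any $g$ on the given
range. Hence we may alter $g$ by a sequence whose mean square is below
every power of $1/L$. We replace its prime part by the von Mangoldt
function. By the fundamental lemma we replace $1_{m\text{ rough}}$ by
$\sum_{d\mid m}\lambda_d$, with sieve weights $|\lambda_d|\leq 1$ of
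level $X^{1/10}$. We also restrict to $(m,qh)=1$.

Write $f(\chi,\tau)=\sum f(n)\chi(n)|n|^{-i\tau}$ for characters $\chi$
modulo $q|h|$, and use the same notation for $\gamma$, $G$ and $g$. Put
$H=\lfloor P/(30R)\rfloor$ and $T_0=Px/(H|h|)$. The left side of
\eqref{maj} is
\begin{align*}
&\ll H^{-2}\sum_n\Big|\sum_{j\leq H}e(jl/q)f(n+jh)\Big|^2
\ll\frac{L}{(Hh)^2}\sum_\chi\int\Big|\sum_{y<n\leq y+H|h|}
f(n)\chi(n)\Big|^2dy\\
&\ll\frac{L}{Px}\sum_\chi\int|\gamma(\chi,\tau)G(\chi,\tau)|^2
\min(1,T_0^2/\tau^2)\,d\tau,
\end{align*}
by Parseval's identity, orthogonality of characters, and the usual
Plancherel bound for short sums. Recall the mean value theorem
\[
\sum_\chi\int_{|\tau|\leq T_1}|v(\chi,\tau)|^2d\tau\ll
(q|h|T_1+N_1)\sum|v(n)|^2
\]
for sequences $v$ of length $N_1$. Applied to $f$, it shows that
$|\tau|>Px/|h|$ contributes $\ll PxL^{O(A)}H^{-2}$. Applied to $G$, it
disposes of the points with $|\gamma(\chi,\tau)|\leq PL^{-C_1}$, if
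$C_1$ is large. Applied to $\gamma(\chi,\tau)^j$ with
$j=\lceil 2L/\log P\rceil$, it shows that the remaining set $\cT$ of
pairs $(\chi,\tau)$ has measure $\ll 2^jj!L^{2C_1j}=x^{o(1)}$. Since
$\gamma(\chi,\tau)G(\chi,\tau)\ll PP_b|g(\chi,\tau)|$, we only need
\begin{equation}\label{exc}
\int_\cT|g(\chi,\tau)|^2\ll X^2L^{-C_2}\qquad\text{for every }C_2 .
\end{equation}
A sum of $\chi(n)n^{-i\tau}$ over an interval in $[1,N_1]$ is
$\ll 1_{\chi=\chi_0}N_1/(1+|\tau|)+x^{1/2+o(1)}$ on $\cT$, by the
hybrid P\'olya--Vinogradov inequality. So the sieve part of
$g(\chi,\tau)$, and any Type I sum of level $X^{1/5}$, is
\begin{equation}\label{typeI}
\ll 1_{\chi=\chi_0}XL^{O(1)}/(1+|\tau|)+X^{9/10}.
\end{equation}
By \cite{O3} and the explicit formula, \eqref{typeI} also holds for the
prime part. For $\chi=\chi_0$ and $|\tau|\leq L^{C_3}$ the two parts
cancel to within $XL^{-C}$ for every $C$, by the prime number theorem
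and the fundamental lemma. This proves \eqref{exc}.

For fixed $h$ we can do without \cite{O3}. The modulus is now
$\ll R$, so the Siegel--Walfisz theorem and the fundamental lemma cover
$|\tau|\leq L^{C_3}$ for all $\chi$. For larger $|\tau|$ apply
Vaughan's identity with both parameters $X^{1/10}$. The Type I sums
satisfy \eqref{typeI}. By dyadic subdivision and Perron's formula, the
Type II sum is a superposition, of total weight $L^{O(1)}$, of products
$v_1(\chi,\tau+\tau')v_2(\chi,\tau+\tau')$ with $|\tau'|\leq x^2$. The
lengths satisfy $N_1,N_2\gg X^{1/10}$ and $N_1N_2\asymp X$, the
coefficients of $v_1$ are $\mu(n)$, and those of $v_2$ are $O(L)$. The
Vinogradov--Korobov zero-free region gives $v_1\ll N_1L^{-C}$ for every
$C$. Van der Corput's method gives
$\sum_{n\sim N_2}n^{i\tau}\ll N_2/(1+|\tau|)+N_2^{1-c_0}$ for
$|\tau|\leq x^2$, with an absolute $c_0>0$. By Hal\'asz--Montgomery
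duality,
\[
\int_\cT|v_2|^2\ll N_2L^{O(A)}\big(N_2+x^{o(1)}N_2^{1-c_0}\big),
\]
and \eqref{exc} follows again.
\end{proof}

We can now deduce Theorem 3 from the Proposition. For squarefree
$\Lambda$ put $F(\Lambda,y)=(\Lambda X)^{-1/2}g(y/\Lambda)$. This is
tame, and $\|F\|^2\ll L$. As $g$ is supported on rough numbers, $VF$ is
the restriction of $F$ to good lists. Almost all lists are good and
squarefree, so $\partial VF-G_0$ is small. By Lemma 1, the operators
$M_i$, $\Phi(M_a)$, $\Psi(M_a)$, $\Psi(M_b)$ send small functions to
small functions. Lemma 2 and $\Phi(z)=1-\Psi(z)z$ now show that
$TF-G_h$ and $(1-M_{i_0})TF-G_h$ are small. Lemma 1 for $B$ gives
\[
\langle ZG_h,G_h\rangle=\langle BF,F\rangle+O(L^{-2})\ll L^{-1.01}.
\]
Writing $y=Daa'm$, we find that the left side is
\[
x^{-1}\E_{D,a,a'}(aa')^{1/2}\sideset{}{^*}\sum_mG(a'm+h)G(am+h).
\]
We may drop the condition that $Daa'$ be squarefree, and exclude the
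$m$ which share an $a$-prime with $Daa'$, at a cost $L^{O(1)}/Q_0$.
What remains is $P_a/x$ times the sum in Theorem 3.

\medskip

We turn to the Proposition, and from now on work on $\cX$. Let $\cK$ be
the space of all functions $u(E,y)$ of an arbitrary list $E$ and of
$y\in\cX$, with $\|u\|^2=\E_E\E_y|u|^2$. Our earlier space embeds
isometrically in $\cK$, as the functions which vanish for
non-squarefree $E$ and do not depend on $y_p$ for $p\mid E$. We call
these \emph{admissible}. For numbers, functions or operators, $\approx$
means that the difference has size $\ll L^{C-A}$, where $C$ depends
only on $\kappa$. We write $\lesssim$ for an inequality which holds up
to a factor $O(L^{O(c)})$ and an error of this size.

Let $\Gamma_i$ be the projection on $\cK$ which averages the $i$-th
entry $p_i$ over its cell. Let $\rho_i$ multiply the part of
$u(E,\cdot)$ on which $U=e(\xi)$ by $\rho_P(\xi E/p_i)$, where $(P,2P]$
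is the bank of $p_i$. The $\Gamma_i$ commute with each other, so do the
$\rho_i$, and $\rho_i$ commutes with $\Gamma_i$. Let $N_a,N_b$ be the
means of $\rho_i\Gamma_i$, and $\Gamma_a,\Gamma_b$ those of $\Gamma_i$,
over the positions of $E$ in the $a$-banks and $b$-banks. These four
operators are self-adjoint with spectrum in $[0,1]$.

\begin{Lem}
For $i\neq j$ we have $\Gamma_i(1-\rho_i)S^{\pm1}\Gamma_j\approx 0$ and
$\rho_i\Gamma_j\approx\Gamma_j\rho_i$.
\end{Lem}

\begin{proof}
Fix $\xi$, the other entries, and the cells of $p_i\in(P,2P]$ and
$p_j\in(P',2P']$. Put $\zeta=\xi E/(p_ip_j)$. The first operator sends
$v(p_i)$ to
\[
\big(1-\rho_P(\zeta p_j)\big)\E_{p_i}e(\pm\zeta p_ip_j)v(p_i).
\]
Choose a reduced fraction with $q\leq PP'/R$ and
$|\zeta-l/q|\leq R/(qPP')$. If $q\leq R$, the first factor vanishes.
Otherwise Vinogradov's bilinear estimate bounds the norm of the matrix
$e(\zeta mn)$, $m\leq 2P$, $n\leq 2P'$, by $O((LPP'/R)^{1/2})$. Then
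our operator has norm $\ll L^{A+2}R^{-1/2}=L^{2-A}$.

For the second claim it suffices to show that $\rho_P(\zeta p_j)$ is
within $O(L^{-A})$ of a constant, in the $L^2$ norm on the cell. This
is clear unless it is non-zero with probability at least $L^{-2A}$. In
that case, for some $q\leq R$, we have $\|q\zeta n\|\leq 3R^2/P$ for at
least $P'L^{-O(A)}$ integers $n\leq 2P'$. By Vinogradov's lemma
\cite[Lemma 3.2]{GT}, $\zeta=l'/q'+\beta$ with $(l',q')=1$,
$q'\leq L^{O(A)}$ and $|\beta|\leq L^{O(A)}/(PP')$. Hence
$\rho_P(\zeta p_j)=1_{q'\leq R}\,w_0(P\beta p_j/R)$, which varies by
$O(L^{-A})$ on a cell.
\end{proof}

We need a way to say that a function remembers a prime divisor of
$y+jh$. Put $\delta_p(y)=p1_{p\mid y}-1$. In the coordinate $y_p$, let
$\pi_{p,j}$ be the orthogonal projection onto the multiples of
$\delta_p(y+jh)$, and $\Delta_p$ that onto the functions of mean zero.
Then $\sum_{j\bmod p}\pi_{p,j}=\frac p{p-1}\Delta_p$. Define the
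projection
\[
\Pi^a_j=1-\prod_{a\text{-primes }p}(1-\pi_{p,j})\leq
\sum_{a\text{-primes }p}\pi_{p,j},
\]
and $\Pi^b_j$ similarly. We write $\Pi_j$ for either, and note that
$U^{j'}\Pi_j=\Pi_{j+j'}U^{j'}$. If $v$ has degree at most $d$ in the
coordinates concerned, then $\sum_p\|\Delta_pv\|^2\leq d\|v\|^2$.
Suppose that $j$ is random, and lies in each class modulo $p$ with
probability at most $\beta$ whenever $p$ is one of these coordinates
and $\Delta_pv\neq 0$. It follows that
\begin{equation}\label{hit}
\E_j\|\Pi_jv\|^2\leq 2d\beta\|v\|^2 .
\end{equation}
The operators $\Gamma_i$, $\rho_i$, $S$, $\Pi_j$ commute with all
$\Delta_p$, so they do not raise the degree. The last three preserve
admissibility.

\begin{Lem}
Let $u$ be admissible, of degree at most $4L$ and norm at most $1$.

{\rm (a)} $\Gamma_iu\approx u'$ for an admissible $u'$ of no larger
degree.

{\rm (b)} $\Pi_j\rho_iu\approx 0$ and $\rho_i\Pi_ju\approx 0$, even if
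$j$ depends on $E$.

{\rm (c)} $M_iu\approx\rho_i\Gamma_iu$.
\end{Lem}

\begin{proof}
All errors here will be $\ll L^{O(A)}Q_0^{-1/2}$. Fix $E'=E/p_i$ and
the cell $I$ of $p_i$. Let $v$ be any function on $\cX$ of degree at
most $5L$ which is independent of $y_p$ for $p\mid E'$. Each $p\in I$
has probability at most $L^{A+1}/Q_0$, so
\begin{equation}\label{fresh}
\E_{p\in I}\|v-1_{p\nmid E'}(1-\Delta_p)v\|^2\ll L^{A+2}Q_0^{-1}\|v\|^2 .
\end{equation}
Taking $v=\Gamma_iu$ gives (a).

For $p\nmid E'$ use $\delta_p(y)=\sum_{0<l<p}e(ly/p)$, and diagonalize
$U$ in the other coordinates. This gives
\[
\|\pi_{p,j}\rho_i\|^2\leq\sup_\alpha\frac1{p-1}\sum_{0<l<p}
\rho_P(\alpha+l/p)^2\ll R^3/Q_0 .
\]
Hence
$\|\Pi_j\rho_iv\|^2\leq\sum_p\|\pi_{p,j}\rho_i\Delta_pv\|^2\ll
LR^3Q_0^{-1}\|v\|^2$. Both operators preserve the space of such $v$, so
the same bound holds for $\rho_i\Pi_jv$ by taking adjoints. This proves
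(b).

For (c), let $\Pi_0$ belong to the kind of bank containing $I$. The
inner product of $v$ with $\delta_p$ in the coordinate $y_p$ is
$v|_{y_p=0}-(1-\Delta_p)v$, and $\|\delta_p\|^2=p-1$. Therefore
\begin{equation}\label{eval}
\E_{p\in I}\big\|v|_{y_p=0}-(1-\Delta_p)v\big\|^2
\ll L^{A+1}\sum_{p\in I}\|\pi_{p,0}v\|^2\ll L^{A+2}\|\Pi_0v\|^2 .
\end{equation}
The bracket in the definition of $M_i$ is $\Gamma_iu+v_1$, where
$v_1=\E_{p\in I}\delta_pu(E'p,\cdot)$. We have $v_1=\Pi_0v_1$, and
$\|v_1\|\ll L^{O(A)}$ by the dual of \eqref{eval}. For $p\nmid E'$ we
get $M_iu(E'p,\cdot)$ by applying the truncated Fourier series of
$\rho_i$ to the bracket, and then setting $y_p=0$. By the bounds just
proved, the first step gives $\rho_i\Gamma_iu$ up to an acceptable
error, and $\Pi_0$ nearly annihilates this function. By \eqref{eval}
and \eqref{fresh}, the second step changes it by an acceptable amount.
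\end{proof}

These approximations extend to our polynomials. Let $M$ be the
compression of $M_a$ to the admissible functions of degree at most
$4L$. On this space $M\approx N_a$, so the spectrum of $M$ is within
$L^{C-A}$ of $[0,1]$. Express $\Phi(M)$ and $\Phi(N_a)$ by Cauchy's
formula on the contour at distance $r^{-2}$ from $[0,1]$. The resolvent
identity then loses only a fixed power of $r$. Since $M_a$ raises the
degree by at most one, we obtain
\[
\Phi(M_a)u\approx\Phi(N_a)u
\]
for admissible $u$ of degree at most $3L$ and norm $\lesssim 1$. The
same holds for $\Psi$ and for $M_b$. With Lemma 4(c), this proves the
cases $\eta=L$ of the Proposition. The same formula and Lemma 3 show
that $\Phi(N_a)$ and $\Phi(N_b)$ commute with all $\Gamma_i$ and
$\rho_i$ up to $\approx$.

Put
\[
J_a=\prod_i(1-\Gamma_i),\qquad
W_a=\Big(\frac{1+\sum_i\Gamma_i}{t}\Big)^{K/2},
\]
where $i$ runs over the positions of $E$ in the $a$-banks. Define
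$J_D,W_D$ in the same way using only those positions which belong to
$D$. Define $J_b,W_b$ using the positions of $E$ in the $b$-banks and
the exponent $K'/2$. We shall use the identity
\begin{equation}\label{tel}
1-\prod_i(1-\Gamma_i)=\sum_i\Gamma_i\prod_{j<i}(1-\Gamma_j).
\end{equation}
Since $r^2\leq t$, the decay of $\Phi$ gives
\begin{equation}\label{damp}
\|W_a\Phi(\Gamma_a)\|\ll r^{-K},\qquad
\|W_b\Phi(\Gamma_b)\|\ll r^{-K'}.
\end{equation}
Write $\bar u(D,y)=\E_au(Da,y)$. If $f$ is symmetric in each $b$-bank
and $u$ is symmetric in each $a$-bank, then
\begin{equation}\label{sym}
\|W_b^{-1}\E_bf\|\leq\|f\|,\qquad\|W_D^{-1}\bar u\|\leq\|u\|,\qquad
\|\bar u\|\leq\|W_a(1-J_a)u\| .
\end{equation}
To see this, let $n_\nu$ be the sum of the $t$ projections $\Gamma_i$
of bank $\nu$, and let $\Gamma$ be the product of the $\Gamma_i$ over
the positions making up $b$. Then
$\|W_b^{-1}\E_bf\|\leq\|W_b^{-1}\Gamma f\|$. On the range of $\Gamma$
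the operator $W_b^2$ equals $((1+\sum n_\nu-K')/t)^{K'}$, which is
invariant under permutations. By symmetry we may therefore replace
$\Gamma$ in the quadratic form by its symmetrization $\prod(n_\nu/t)$.
Where this product is non-zero, each $n_\nu$ is at most
$1+\sum n_\nu-K'$. This proves the first inequality. The other two
follow from the same symmetrization in the $a$-banks.

Now let $f$ have degree at most $L$ and norm at most $1$. We decompose
$Tf$. For a function of one coordinate,
$\|v\|_*^2=4\|v\|^2-3|\E v|^2$, so multiplication by $1_{p\nmid y}$
increases $\|v\|_*^2$ by a factor at most $1+3/p$. Thus
$\|Vf\|_*\ll 2^L$, and the part of $Vf$ of degree $>2L$ has norm
$\ll 2^{-L}$. Hence $\partial Vf=\varphi+\psi$, with an error of norm
$Q^{O(1)}2^{-L}$, where $\varphi$ and $\psi$ are the parts of degree at
most $2L+\kappa$ of
\[
\E_b\,Vf(Eb,y)\qquad\text{and}\qquad
\E_b\,(b1_{b\mid y}-1)Vf(Eb,y).
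\]
The error is harmless, as the filters have norm $Q^{O(r)}$. Both
$\varphi$ and $\psi$ are admissible and symmetric, have norm
$\lesssim 1$, and vanish unless $E$ extends to a good list. By
\eqref{sym}, $\|W_b^{-1}\varphi\|\leq 1$. Since
$b1_{b\mid y}=\prod_{p\mid b}(1+\delta_p)$, we have $\psi=\Pi^b_0\psi$.
Moreover $\Pi^a_{-E}$ acts only on the $a$-coordinates, in which $Vf$
has degree at most $L$, and it preserves the support condition on the
$b$-coordinates which makes $\partial$ bounded. So symmetry, goodness
and \eqref{hit} give
\begin{equation}\label{psi}
\|\Pi^a_{-E}\psi\|^2\lesssim\E_\Lambda\,t^{-K'}\sum_{b\subset\Lambda}
\|\Pi^a_{-\Lambda/b}Vf(\Lambda,\cdot)\|^2\lesssim Lt^{-K'}.
\end{equation}

By Lemma 4(b), every $\rho_i$ nearly annihilates $\psi$ and
$S\psi=\Pi^b_ES\psi$. The filters therefore leave these functions
unchanged up to $\approx$, and
\[
Tf\approx u_0+u_1+u_2+u_3,
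\]
where
\begin{align*}
u_0&=(1-\Pi^a_0)S\psi,&u_1&=\Pi^a_0S\psi,\\
u_2&=\Phi(N_a)SJ_b\varphi,&u_3&=\Phi(N_a)S(1-J_b)\Phi(N_b)\varphi .
\end{align*}
We used $J_bN_b=N_bJ_b=0$. All four functions are symmetric and have
degree at most $3L$ and norm $\lesssim 1$. The first two are
admissible, and the others are so up to $\approx$ by Lemma 4. From
\eqref{psi} and $J_bW_b=t^{-K'/2}J_b$ we get
\begin{equation}\label{u12}
\|u_1\|\lesssim L^{1/2}t^{-K'/2},\qquad\|u_2\|\leq t^{-K'/2}.
\end{equation}
For $u=u_0$ or $u=u_1$ we have $u=\Pi^b_Eu$. Thus
$\|\bar u\|^2=\E_{D,a}\langle\Pi^b_{Da}\bar u(D,\cdot),u(Da,\cdot)\rangle$,
and \eqref{hit}, with $a$ varying, yields
\begin{equation}\label{mean}
\bar u_0\approx 0,\qquad\bar u_1\approx 0 .
\end{equation}

For $u_3$ we claim that
\begin{equation}\label{u3}
\Pi^a_0u_3\approx 0,\qquad
\rho_{i_0}\Gamma_{i_0}u_3\approx\Gamma_{i_0}u_3,\qquad
\|W_a(1-J_a)u_3\|\lesssim r^{-\kappa}.
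\end{equation}
For the first, write $\Phi(N_a)=1-N_a\Psi(N_a)$. Lemma 4(b) disposes of
the second term. By \eqref{tel}, the first term is a sum of functions
$\Pi^a_0S\Gamma_iv=S\Pi^a_{-E}\Gamma_iv$ with $v$ nearly admissible. As
$p_i$ varies in its cell, $\Gamma_iv$ stays fixed, while $-E$ lies in a
given class modulo $p\nmid E/p_i$ with probability $\ll L^{A+1}/Q_0$.
So \eqref{hit} applies. Next, Lemma 3 and \eqref{tel} give
$(\Gamma_i-\rho_i\Gamma_i)S(1-J_b)\approx 0$ for every position $i$ in
an $a$-bank. Commuting this past $\Phi(N_a)$ proves the second claim.
Since $N_a$ and $\Gamma_a$ nearly commute, the resolvent identity also
gives
\[
\Phi(N_a)S(1-J_b)\approx\Phi(\Gamma_a)S(1-J_b).
\]
In the same way $(1-J_a)S\Phi(N_b)\approx(1-J_a)S\Phi(\Gamma_b)$.
Therefore
\[
(1-J_a)u_3\approx\Phi(\Gamma_a)(1-J_a)S(1-J_b)\Phi(\Gamma_b)\varphi,
\]
and \eqref{damp} proves the third claim.

It follows that $(1-M_{i_0})Tf\approx u_0+u_1+u_2+u_4$, where
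\[
u_4=u_3-\rho_{i_0}\Gamma_{i_0}(u_2+u_3)
\approx(1-\Gamma_{i_0})u_3-\rho_{i_0}\Gamma_{i_0}u_2 .
\]
Here $\Pi^a_0u_4\approx 0$ by \eqref{u3} and Lemma 4(b). The mean of
$(1-\Gamma_{i_0})u_3$ over $a$ vanishes, because $i_0$ is one of the
positions making up $a$. Together with \eqref{sym} this gives
\begin{equation}\label{u34}
\begin{gathered}
\|\bar u_3\|\lesssim r^{-\kappa},\qquad\|\bar u_4\|\lesssim t^{-K'/2},\\
\|W_au_3\|+\|W_au_4\|\lesssim t^{-K/2}+t^{-K'/2}+r^{-\kappa}.
\end{gathered}
\end{equation}

Next we extend the form of $Z$ to $\cK$. Let $\iota_{a'}(y)$ be the
indicator that every $a$-prime dividing $y$ divides $a'$. For $v$ on
$\cX$ put
\[
\cE_{a'}v=\iota_{a'}\cdot v|_{y_p=0\ (p\mid a')} .
\]
Then $\E_{a'}\|\cE_{a'}v\|^2\lesssim\|v\|^2$, since each $y$ arises
from at most one $a'$. Hence the Hermitian form
\[
[u,u']=\E_{D,a,a'}\big\langle\cE_{a'}u(Da,\cdot),\,
\cE_au'(Da',\cdot)\big\rangle
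\]
satisfies $|[u,u']|\lesssim\|u\|\,\|u'\|$. For admissible $u,u'$ of
norm $\lesssim 1$ we have $[u,u']\approx\langle Zu,u'\rangle$. Indeed,
the terms with $Daa'$ squarefree agree up to the factor
$\prod(1-1/p)=1+O(t/Q_0)$, taken over the $a$-primes $p\mid Daa'$. If
$a$ and $a'$ share a prime, evaluation in that coordinate does nothing,
so these terms are negligible because they have probability
$O(L/Q_0)$.

On the kernel of $\pi_{p,0}$, setting $y_p=0$ is the same as averaging
over $y_p$. For random $p$ this hardly changes a function of degree at
most $3L$, as in \eqref{fresh}. So if $u$ is one of $u_0,u_3,u_4$, then
$\cE_{a'}u\approx\iota_1u$ in mean square over $a'$, and
\begin{equation}\label{nohit}
[u,u']\approx\E_{D,a}\big\langle\iota_1u(Da,\cdot),\,
\cE_a\bar u'(D,\cdot)\big\rangle .
\end{equation}

Decompose $Tf'\approx u_0'+u_1'+u_2'+u_3'$ in the same way, where
$\|f'\|\leq 1$. Then $\langle Bf,f'\rangle$ is, up to $\approx$, the
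sum of the sixteen terms $[u_i,u_j']$ with $i\in\{0,1,2,4\}$ and
$j\in\{0,1,2,3\}$. We go through the pairs $(i,j)$, using \eqref{nohit}
in either argument.

The seven pairs in $\{0,4\}\times\{0,1\}$ or $\{0,1\}\times\{0,3\}$
contribute $\approx 0$, by \eqref{nohit} and \eqref{mean}.

For $(4,3)$ we may replace $\cE$ by $\iota_1$ on both sides. This gives
the bound $\|\bar u_4\|\,\|\bar u_3'\|\lesssim t^{-K'/2}r^{-\kappa}$.

For $(4,2)$, note that $W_D$ commutes with $\cE_a$ and $\iota_1$, and
that $W_D^2\leq W_a^2$. By \eqref{nohit}, \eqref{sym}, \eqref{u12} and
\eqref{u34} the term is
\[
\lesssim\|W_au_4\|\,\|W_D^{-1}\bar u_2'\|\lesssim
t^{-\kappa/2}+t^{-K'}+t^{-K'/2}r^{-\kappa}.
\]
The pair $(2,3)$ is treated in the same way.

The pairs $(2,2)$, $(1,2)$ and $(2,1)$ give $\lesssim L^{1/2}t^{-K'}$
by \eqref{u12}.

For $(0,2)$ we may insert $\Pi^b_{Da}$ before $\cE_a\bar u_2'$ in
\eqref{nohit}, because $u_0=\Pi^b_Eu_0$. The part $J_D\bar u_2'$ has
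norm at most $t^{-K/2}\|u_2'\|\leq t^{-\kappa/2}$ by \eqref{sym}. By
\eqref{tel}, the rest is a sum of functions each of which stays fixed
as some $a$-entry of $D$ varies in its cell. Up to $\approx$, they do
not depend on $y_p$ for the $b$-primes $p\mid D$. Since $\cE_a$ does
not touch the $b$-coordinates, \eqref{hit} shows that their
contribution is $\approx 0$. So this term, and likewise $(2,0)$, is
$\lesssim t^{-\kappa/2}$.

The last pair is $(1,1)$. The two sides of the inner product lie in the
ranges of $\Pi^b_{Da}$ and $\Pi^b_{Da'}$. The commutator of $\pi_{p,j}$
and $\pi_{p,j'}$ has norm $O(1/p)$, so on functions of degree at most
$3L$ in the $b$-coordinates these two projections commute up to
$O(L/Q_0)$. We may therefore apply $\Pi^b_{Da'}$ on the left and
$\Pi^b_{Da}$ on the right. By symmetry, goodness and \eqref{hit},
\begin{align*}
\E_{D,a,a'}\|\Pi^b_{Da'}\cE_{a'}u_1(Da,\cdot)\|^2
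&=\E_{E,a'}\,t^{-K}\sum_{a\subset E}
\|\Pi^b_{Ea'/a}\cE_{a'}u_1(E,\cdot)\|^2\\
&\lesssim Lt^{-K}\|u_1\|^2\lesssim L^2t^{-\kappa}.
\end{align*}
The same holds for $u_1'$, so the term is $\lesssim L^2t^{-\kappa}$.

Altogether
\[
|\langle Bf,f'\rangle|\lesssim t^{-\kappa/2}+t^{-K'/2}r^{-\kappa}
+L^{1/2}t^{-K'}+L^2t^{-\kappa}.
\]
Since $K'\geq 3$ and $\kappa\geq 5$, the four terms are
$\ll L^{-2.1}$, $L^{-2.035}$, $L^{-2.02}$ and $L^{-2.2}$. Taking $c$
small and $A$ large proves the Proposition, and with it Theorems 3, 2
and 1.

For $\kappa\leq 4$ the first term could only be made smaller than
$L^{-2}$ by taking $t>L$, which Lemma 1 does not allow. So the argument
says nothing about $\Omega(n)=\Omega(n+1)=3$ or
$\omega(n)=\omega(n+1)=2$.

\begin{thebibliography}{99}
\bibitem{GGPY} D. A. Goldston, S. W. Graham, J. Pintz, C. Y.
Y{\i}ld{\i}r{\i}m, Small gaps between almost primes, the parity
problem, and some conjectures of Erd\H{o}s on consecutive integers,
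Int. Math. Res. Not. (2011), 1439--1450.
\bibitem{GT} B. Green, T. Tao, The quantitative behaviour of polynomial
orbits on nilmanifolds, Ann. of Math. 175 (2012), 465--540.
\bibitem{HB} D. R. Heath-Brown, The divisor function at consecutive
integers, Mathematika 31 (1984), 141--149.
\bibitem{HR} H. A. Helfgott, M. Radziwi{\l}{\l}, Expansion,
divisibility and parity, arXiv:2103.06853.
\bibitem{IK} H. Iwaniec, E. Kowalski, Analytic Number Theory, American
Mathematical Society, 2004.
\bibitem{Lich} J. D. Lichtman, Improved bounds for the binary Chowla
conjecture, arXiv:2611.28392.
\bibitem{LWW} G. L\"u, Z. Wang, J. Wu, On the
Hardy--Littlewood--Chowla conjecture, arXiv:2610.20242.
\bibitem{MR} K. Matom\"aki, M. Radziwi{\l}{\l}, Multiplicative
functions in short intervals, Ann. of Math. 183 (2016), 1015--1056.
\bibitem{O1} OpenAI, Weighted dilation graphs, smooth shifted primes
and totient fibers, preprint, 24 September 2026,
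github.com/openai/math.
\bibitem{O2} OpenAI, The Poisson--Dirichlet law for prime predecessors,
preprint, 24 September 2026, github.com/openai/math.
\bibitem{O3} OpenAI, The quasi-Riemann hypothesis: a zero-free
half-plane $\Re s>7/8$, preprint, 30 September 2026,
github.com/openai/math.
\bibitem{Pil} C. Pilatte, Improved bounds for the two-point logarithmic
Chowla conjecture, arXiv:2310.19357.
\bibitem{SP} J.-C. Schlage-Puchta, The equation
$\omega(n)=\omega(n+1)$, Mathematika 50 (2003), 99--101.
\bibitem{Tao} T. Tao, The logarithmically averaged Chowla and Elliott
conjectures for two-point correlations, Forum Math. Pi 4 (2016), e8.
\bibitem{TT} T. Tao, J. Ter\"av\"ainen, Quantitative correlations and
some problems on prime factors of consecutive integers,
arXiv:2512.01739.
\bibitem{Wal} M. N. Walsh, Shifted convolutions of divisor functions,
arXiv:2610.40439.
\end{thebibliography}
\end{document}
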